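\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}[Prop]{Lemma}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmAp}{Theorem A$'$}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmBp}{Theorem B$'$}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{Rmk}[Prop]{Remark}
\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\CPSH}{CPSH}
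\DeclareMathOperator{\Res}{Res}

\title[Degenerations of plurisubharmonic functions]{Degenerations of plurisubharmonic functions and the Calabi--Yau theorem over a Banach ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that pluripotential theory varies continuously with the fiber in the Berkovich analytification of a smooth projective scheme over any Banach ring. Envelopes are continuous on the total space, normalized plurisubharmonic functions form a compact and continuous family, and the Monge--Amp\`ere equation can be solved continuously across Archimedean and non-Archimedean fibers. In particular, non-Archimedean plurisubharmonic functions over $\C(\!(t)\!)$ are exactly the large scale limits of complex ones.
\end{abstract}
\maketitle

\section*{Introduction}
Let $\cX\subset\P^N\times\C^*$ be an algebraic family whose fibers $X_a$ are connected manifolds for $0<|a|\ll1$, and set $\rho(a)=1/\log|a|^{-1}$. Jonsson~\cite{Jon16} proved that the amoebae of the $X_a$, multiplied by $\rho(a)$, converge to a tropical variety. The reason is that the $X_a$ themselves converge, inside a compact \emph{hybrid space} $\cX^\sharp$, to the Berkovich analytification $X_0$ of the family over $\C(\!(t)\!)$.

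An amoeba records the values of the functions $\log|z_i|$. These are the simplest plurisubharmonic (psh) functions. In K\"ahler geometry one needs the limits of all the others, including those that solve a differential equation on each fiber and have no algebraic dependence on $a$.

Let $\omega$ be the Fubini--Study form and $\cP_a$ the set of $\omega$-psh functions on $X_a$ with supremum zero. Let $\cP_0$ be the corresponding set on $X_0$, where a psh function is by definition a decreasing limit of \emph{Fubini--Study functions}
\[
  \frac1m\max_j\left(\log\frac{|F_j|}{\max_i|z_i|^m}+c_j\right),
\]
with $F_j$ forms of degree $m$ and $c_j\in\R$.
\begin{ThmA}
We have $\lim_{a\to0}\rho(a)\cdot\cP_a=\cP_0$.
\end{ThmA}
Here functions $\psi_j$ on varying fibers converge to $\psi$ if $\sup(\psi_j-f)\to\sup(\psi-f)$ for every continuous function $f$ on $\cX^\sharp$. The theorem makes two assertions. Every net $\psi_j\in\rho(a_j)\cP_{a_j}$ with $a_j\to0$ has a subnet converging to an element of $\cP_0$, and every neighborhood of an element of $\cP_0$ meets $\rho(a)\cP_a$ for all small $a$.

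Nothing in this depends on the base being a disc. Let $k$ be any Banach ring, with Berkovich spectrum $B$, and let $X\subset\P^N_k$ be smooth and projective, with geometrically connected fibers. Its analytification $X^\an$ is a compact space fibered over $B$. Each fiber $X_b$ is a complex manifold, the quotient of one by conjugation, or a non-Archimedean space, and all residue characteristics may occur in the same family. Let $\cP$ be the set of all psh functions with supremum zero on all the fibers, topologized as above.
\begin{ThmAp}
The space $\cP$ is compact, and the map $\cP\to B$ is continuous and open.
\end{ThmAp}

Our main result concerns the Monge--Amp\`ere equation. A continuous psh function $\f$ on $X_b$ defines a probability measure $\MA(\f)$, constructed by Bedford and Taylor~\cite{BT82} or by Chambert-Loir~\cite{CL06} according to the type of the fiber. Call a function on $X^\an$ \emph{H\"older} if it is H\"older continuous for the chordal distance on all geometric fibers, with uniform constants. Fubini--Study functions are examples.
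\begin{ThmB}
Let $\chi$ and $g\ge0$ be continuous functions on $X^\an$. Assume that $\chi$ is H\"older and psh on each fiber, and that $\int_{X_b}g\,\MA(\chi)=1$ for all $b$. Then there is a unique continuous function $\f$ on $X^\an$ that is psh with supremum zero on each fiber and satisfies
\[
  \MA(\f)=g\,\MA(\chi)\quad\text{on $X_b$ for every $b\in B$.}
\]
\end{ThmB}
When $B$ is a point, results of this kind are due to Yau~\cite{Yau78} and Ko{\l}odziej~\cite{Kol98} over $\C$, see also~\cite{DDG14}, and to Boucksom, Favre and Jonsson~\cite{BFJ15,BJ22} over discretely or trivially valued fields of residue characteristic zero. Theorem~B says that the solutions in these different theories are restrictions of one continuous function. It follows from Theorem~B$'$ in~\S\ref{S5}, which gives a necessary and sufficient condition for continuity within a larger class of measures. Weak continuity of the measures alone is not sufficient, see Remark~\ref{R:weak}.

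The closest earlier result is due to Li~\cite{Li25}. For a polarized one-parameter degeneration of Calabi--Yau manifolds, he approximates the Ricci-flat potentials uniformly by Fubini--Study functions, and proves that they converge to the non-Archimedean Calabi--Yau potential. Corollary~\ref{C:seq} gives the approximation, and convergence to a non-Archimedean solution, along arbitrary sequences in a base of any dimension and for all volume forms with polynomially bounded densities. We do not compute the limit measure in that generality; for one-parameter families see~\cite{BJ17}.

\smallskip
These results rest on a continuity property of envelopes. For a continuous function $f$ on $X^\an$, define $P(f)$ on each fiber as the supremum of the psh functions lying below $f$.
\begin{ThmC}
The function $P(f)$ is continuous on $X^\an$. The equilibrium measures $\MA(P(f))$ on the fibers $X_b$ depend continuously on $b$.
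\end{ThmC}
Lower semicontinuity is clear, since a Fubini--Study function on one fiber spreads to its neighbors. The problem is to rule out better competitors, of unbounded degree, on the neighboring fibers. We do this in two steps. First, a competitor $\f$ has nearly maximal energy as soon as $\int(f-\f)\MA(\f)$ is small, and this is an open condition on $b$. Second, a small gap in energy forces a small pointwise gap, with constants independent of the field. This is proved using finite projections and the submean inequality, and the same estimate drives the proof of Theorem~B. Along the way we obtain a version of Demailly's approximation theorem that is uniform over all valued fields (Theorem~D in~\S\ref{S4}).

\smallskip
We now describe related work. Hybrid spaces go back to Berkovich~\cite{Ber09}. Favre~\cite{Fav20} and Pille-Schneider~\cite{PS23} developed pluripotential theory on them, starting from psh metrics on the total space, and proved that the associated Monge--Amp\`ere measures vary continuously. Related continuity results are due to Poineau~\cite{Poi22} for the projective line over $\Z$, and to Guo, Shang, Yang and Yuan~\cite{GSYY26} over a non-Archimedean base. The case of a general Banach ring is asked about in~\cite[Question~4.9]{PS23}; Proposition~\ref{P:MA} answers this in our setting.

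On a single smooth non-Archimedean variety, continuity of envelopes was proved for curves in~\cite{Thu05}, and over discretely or trivially valued fields of residue characteristic zero in~\cite{BFJ16,BJ22}. See~\cite{GJKM19,FGK22} for conditional results in other characteristics, and~\cite{Wu26,FHX26} for recent work allowing singularities, which we do not treat. We need the statement over every field, so a proof is included in that of Theorem~C.

Several of our tools are borrowed. The iterated Cauchy--Schwarz inequality comes from~\cite{Blo03,BBGZ13}, the variational method from~\cite{BBGZ13,BFJ15}, and the iteration in~\S\ref{S5} is modeled on~\cite{Kol98}. The regularity condition on measures is inspired by~\cite{DDG14}. Rings of bounded sequences are used to study degenerations in~\cite{FG24}.

\smallskip
The paper is organized as follows. After the preliminaries in~\S\ref{S1}, we treat Monge--Amp\`ere measures in families in~\S\ref{S2}. Theorem~C is proved in~\S\ref{S3}, Theorems~A and~A$'$ in~\S\ref{S4}, and Theorem~B in~\S\ref{S5}.

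\section{Analytification and psh functions}\label{S1}
\subsection{Bases}
A \emph{base} is a commutative ring $R$ together with a set $B$ of multiplicative seminorms on $R$ that is compact for pointwise convergence. A Banach ring with its spectrum is an example~\cite{Ber90}. We prove all the theorems over an arbitrary base. To \emph{shrink} the base around $b$ means to invert an element $a$ with $|a|_b\ne0$ and to replace $B$ by a small compact neighborhood of $b$.

A \emph{field over $B$} is a complete valued field $K$ with a homomorphism $R\to K$ that induces a point of $B$. The completed residue fields $\cH(b)$ are examples. All absolute values satisfy the triangle inequality, so the Archimedean ones are of the form $|\cdot|_\infty^\rho$ with $0<\rho\le1$. We call $K$ \emph{large} if it is algebraically closed and $|K^*|=\R_{>0}$. Any two complete extensions of a complete field embed in a common large extension.

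Throughout, $X\subset\P^N_R$ is a closed subscheme, smooth over $R$, whose fibers are geometrically connected of dimension $n\ge1$ and degree $V$. The space $X^\an$ is glued from the spaces of multiplicative seminorms on affine charts whose restrictions to $R$ lie in $B$. It is compact, and the fiber $X_b$ of $\lambda\colon X^\an\to B$ is the analytification of $X_{\cH(b)}$. By compactness, a strict inequality between continuous functions that holds on $X_b$ also holds on all nearby fibers. If $K$ is large, then $X(K)$ is dense in $X_K^\an$.

\subsection{Ultraproducts}\label{S:ultra}
Let $(K_i)_{i\in I}$ be a set of large fields over $B$, and let $R_I\subset\prod_iK_i$ be the ring of bounded families. An ultrafilter $\fu$ on $I$ defines a seminorm $\lim_\fu|a_i|$ on $R_I$. Thus the Stone--\v Cech compactification $\beta I$ gives a base $(R_I,\beta I)$ mapping to $(R,B)$, and all the fields $\cH(\fu)$ are large. We write $X_I$ for the base change of $X$. The fiber of $X_I^\an$ over $i\in I$ is $X_{K_i}^\an$.

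\subsection{Psh functions}
Let $\hat X$ be the affine cone over $X$ and put $\|x\|=\max_i|x_i|$. A function $\f$ on $X^\an$ corresponds to the function $\hat\f(x)=\f([x])+\log\|x\|$ on the punctured cone. We write $\f\in\FS(X)$ if $\f$ is finite and
\[
  \hat\f=m^{-1}\max_j(\log|F_j|+c_j)
\]
for finitely many forms $F_j$ of degree $m$ over $R$ and constants $c_j\in\R$. This class contains the constants and is stable under maxima and rational convex combinations. It separates points, so the differences of its elements span a dense subspace of $C^0(X^\an)$, by the lattice form of the Stone--Weierstrass theorem.

For a field $K$ over $B$, let $\CPSH(X_K)$ be the uniform closure of $\FS(X_K)$. Let $\PSH(X_K)$ be the set of limits of decreasing nets in $\CPSH(X_K)$, other than $-\infty$. By Dini's lemma, $\CPSH$ consists of the continuous elements of $\PSH$. For Archimedean $K$, Demailly's theorem~\cite{Dem92} shows that $\f$ is psh exactly when $\hat\f$ is psh in the usual sense.

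Every element of $\CPSH(X_b)$ is a uniform limit of restrictions of elements of $\FS(X)$. Indeed, we can approximate the coefficients by fractions of elements of $R$, absorb the denominators into the $c_j$, and take the maximum with a very negative constant.

The \emph{chordal distance}
\[
  d(x,x')=\frac{\max_{i,j}|x_ix'_j-x_jx'_i|}{\|x\|\,\|x'\|}
\]
is a continuous function on $(X\times_RX)^\an$ that vanishes only on the diagonal. For a function $\f$ on $X_K^\an$ and $r>0$, set
\[
  \f^r(x)=\sup\{\f(x')\mid d(x,x')\le r\},
\]
where $(x,x')$ runs over the points of $(X\times X)_K^\an$ with first projection $x$. This operation commutes with field extensions and preserves upper semicontinuity. If $f\in C^0(X^\an)$, then $f^r\to f$ uniformly on $X^\an$ as $r\to0$, by compactness. A function is H\"older if $|f(x)-f(x')|\le Cd(x,x')^\alpha$ on $(X\times_RX)^\an$ for some $C,\alpha>0$.

Given a polydisc centered at the origin, $\tau$ denotes the Haar probability measure on its distinguished boundary in the Archimedean case, and the Dirac mass at its Gauss point otherwise. When the integrand involves other points, the polydisc is taken over a field over which these points are rational. In both cases, analytic functions $G_j$ on the closed polydisc satisfy
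\begin{equation}\label{e:submean}
  \log\max_j|G_j(0)|\le\int\log\max_j|G_j|\,d\tau.
\end{equation}

\subsection{Monge--Amp\`ere measures on a fiber}
Fix a field $K$ over $B$. We use the following known facts; see~\cite{BB10,BBGZ13} in the Archimedean case and~\cite{BE21,BGM22,BJ23} otherwise. All functions are in $\CPSH(X_K)$ unless stated otherwise.

The mixed Monge--Amp\`ere measure $\MA(\f_1,\dots,\f_n)$ is a probability measure, symmetric and affine in each argument, and continuous under uniform convergence. It is compatible with push-forward under field extensions and finite morphisms. For $K$ non-Archimedean and large, and Fubini--Study arguments, it has finite support. Given an $(n-1)$-tuple $\Theta$, the formula
\[
  \langle u,\psi-\psi'\rangle_\Theta=\int u\,\bigl(\MA(\psi',\Theta)-\MA(\psi,\Theta)\bigr)
\]
defines a symmetric, positive semidefinite form on differences of functions in $\CPSH(X_K)$. The symmetry gives
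\begin{equation}\label{e:CLN}
  \left|\int\psi\,\bigl(\MA(\chi,\Theta)-\MA(\chi',\Theta)\bigr)\right|\le2\sup|\chi-\chi'|.
\end{equation}
The \emph{energy} $E$ is increasing and concave, with $E(0)=0$ and
\begin{equation}\label{e:energy}
  E(\psi)-E(\f)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\f)\MA(\psi^{[j]},\f^{[n-j]})
  \le\int(\psi-\f)\MA(\f),
\end{equation}
where $[j]$ indicates an argument repeated $j$ times.

If $P(f)$ is continuous for every $f\in C^0(X_K^\an)$, then
\begin{equation}\label{e:orth}
  \int(f-P(f))\MA(P(f))=0,\qquad
  \frac{d}{dt}\Big|_{t=0}E(P(\f+tf))=\int f\,\MA(\f);
\end{equation}
see~\cite{BB10} and~\cite[Theorem~B]{BGM22}. The hypothesis is classical when $K$ is Archimedean.

Since $X_K$ is irreducible, there is a constant $C_K$ such that
\begin{equation}\label{e:supmean}
  \sup\psi\le\int\psi\,\MA(0)+C_K
\end{equation}
for all $\psi$; this is the submean value property of~\cite[\S1]{BJ23}. Finally, $\MA(\f)=\MA(\psi)$ implies that $\f-\psi$ is constant~\cite{Blo03,YZ17}. For this last fact one may assume that $K$ is large: by Cauchy--Schwarz the hypothesis is equivalent to $\int(\f-\psi)(\MA(\f)-\MA(\psi))=0$, which is unaffected by field extensions.

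\section{Monge--Amp\`ere measures in families}\label{S2}
\begin{Lemma}\label{L:Mahler}
Let $Q\in R[a_1,\dots,a_l]$ be nonzero over every $\cH(b)$, and fix a polyradius. Then $m_b(Q)=\int\log|Q|\,d\tau$, computed over $\cH(b)$, is continuous on $B$.
\end{Lemma}
\begin{proof}
Let $Q_k(a_1^k,\dots,a_l^k)$ be the norm of $Q$ from $R[a]$ to $R[a_1^k,\dots,a_l^k]$. Over an algebraically closed field, it is the product of the $k^l$ translates of $Q$ by $k$th roots of unity, counted with multiplicity. Hence $m_b(Q_k)=k^lm_b(Q)$, where the radii for $Q_k$ are the $k$th powers of the given ones.

Let $\|Q_k\|_b$ be the largest absolute value of a coefficient of $Q_k$, weighted by these radii. This is a positive continuous function of $b$. It equals $\exp m_b(Q_k)$ when $b$ is non-Archimedean. Otherwise, Mahler's inequalities~\cite{Mah62} bound $|\log\|Q_k\|_b-m_b(Q_k)|$ by $\log2$ times the sum of the partial degrees of $Q_k$, which is $O(k^{l-1})$. Thus $k^{-l}\log\|Q_k\|_b\to m_b(Q)$ uniformly on $B$.
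\end{proof}

\begin{Prop}\label{P:MA}
Let $f,\f_1,\dots,\f_n$ be continuous functions on $X^\an$, with the $\f_i$ psh on each fiber. Then $b\mapsto\int_{X_b}f\,\MA(\f_1,\dots,\f_n)$ is continuous.
\end{Prop}
\begin{proof}
By density we may assume $f=\f_0-\f_0'$ with $\f_0,\f_0'\in\FS(X)$. Given $b$ and $\e>0$, each $\f_i$ is within $\e$ of an element of $\FS(X)$ on $X_b$, hence on nearby fibers. By~\eqref{e:CLN} we may therefore assume that all the functions lie in $\FS(X)$.

For such a function, given by $(F_j,c_j)_{j\le l}$, put $F_a=\sum_ja_jF_j$ and consider
\[
  m^{-1}\int\log|F_a|\,d\tau(a),\qquad|a_j|=e^{c_j}.
\]
This defines a continuous psh function on each fiber, within $m^{-1}\log l$ of the original one. The error tends to zero if we replace $(F_j,c_j,m)$ by $(F_j^k,kc_j,km)$ and let $k\to\infty$. So it suffices to treat functions of this averaged form, all with the same $m$. Let $F^{(i)}$ and $F'$ be the generic linear combinations attached to $\f_i$ and $\f_0'$.

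After shrinking the base, the resultant of $n+1$ forms of degree $m$ on $X$ is a polynomial over $R$ whose formation commutes with base change~\cite{KM76}. On each fiber, the standard expression of local heights by resultants (see for example~\cite{CM21}) gives
\begin{multline*}
  m_b\bigl(\Res(F^{(0)},F^{(1)},\dots,F^{(n)})\bigr)-m_b\bigl(\Res(F',F^{(1)},\dots,F^{(n)})\bigr)\\
  =Vm^{n+1}\int_{X_b}(\f_0-\f_0')\MA(\f_1,\dots,\f_n).
\end{multline*}
Indeed, the quotient of the two resultants is the product of $F^{(0)}/F'$ over the $Vm^n$ common zeros of $F^{(1)},\dots,F^{(n)}$, and the $\tau$-average of the normalized counting measure on these zeros is $\MA(\f_1,\dots,\f_n)$. Now apply Lemma~\ref{L:Mahler}.
\end{proof}

\section{Envelopes}\label{S3}
In~\S\ref{S:proj} and~\S\ref{S:key}, the letters $C$ and $c$ denote positive constants that depend only on $X$ and the base. They may change from line to line.

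\subsection{Finite projections}\label{S:proj}
Let $L=(L_0,\dots,L_n)$ be linear forms without common zeros on $X_K$. They define a finite flat morphism $\pi\colon X_K\to\P^n_K$ of degree $V$. We write $Z(y)$ for the fiber of $L\colon\hat X\to\mathbf A^{n+1}$ over $y$, viewed as $V$ points counted with multiplicity. For a polynomial $G$, the coefficients of
\[
  \prod_{z\in Z(y)}(T-G(z))=T^V+a_1(y)T^{V-1}+\dots+a_V(y)
\]
are polynomials in $y$. If $K$ is non-Archimedean, then
\begin{equation}\label{e:roots}
  \max_{Z(y)}|G|=\max_i|a_i(y)|^{1/i}.
\end{equation}
If $K$ is Archimedean, then $\log\max_{Z(y)}|G|$ is psh in $y$. In both cases this logarithm satisfies the submean inequality on polydiscs.

\begin{Lemma}\label{L:proj}
Put $\kappa=1/V!$. For every large field $K$ over $B$, there is a set of at most $C$ linear maps $L$ over $K$, with entries bounded by $C$, such that the following hold over all large extensions of $K$.
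\begin{itemize}
\item[(a)] We have $\|Lx\|\ge c\|x\|$ on $\hat X$.
\item[(b)] If $\|y\|,\|y'\|\le2$, then the points of $Z(y)$ and $Z(y')$ can be matched so that matched points are at distance at most $C\|y-y'\|^\kappa$.
\item[(c)] For each $x\in\hat X$ with $\|x\|=1$, one of the maps $L$ sends $\{x'\in\hat X\mid\|x'-x\|<c\}$ isomorphically, with $C$-Lipschitz inverse, onto a set containing the ball of radius $c^2$ around $Lx$.
\end{itemize}
\end{Lemma}
\begin{proof}
It suffices to find constants that work for any given set $(K_i)_{i\in I}$ of large fields. We may thus assume that the base is $(R_I,\beta I)$, and by compactness we may shrink it around a point $b$. Since the residue field at $b$ is infinite, there are finitely many linear maps $L$ over $R$ that are finite on the cone over $X_b$ and whose \'etale loci cover the punctured cone. After shrinking, they define finite flat morphisms $X\to\P^n_R$, and~(a) holds by compactness.

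For the same reason, at each $x$ with $\|x\|=1$ some Jacobian determinant of $(f_1,\dots,f_{N-n},L)$ has absolute value at least $c$. Here the $f_i$ are taken from a fixed finite set of homogeneous equations of $X$. The inverse function theorem now gives~(c). Its proof by contraction uses only the triangle inequality, so the constants are uniform.

For~(b), choose a linear form $u$ with $\|u\|\le1$ and $|u(z-z')|\ge c\|z-z'\|$ for all $z\in Z(y)$, $z'\in Z(y')$. The product $\prod_{z\in Z(y)}(T-u(z))$ is a polynomial in $(T,u,y)$ over $R$. Its values at $y$ and $y'$ are therefore monic polynomials in $T$, with bounded roots, whose coefficients differ by at most $C\|y-y'\|$. Any root of the first lies within $C\|y-y'\|^{1/V}$ of a root of the second. Divide out these two roots and repeat.
\end{proof}

\subsection{From energy to pointwise bounds}\label{S:key}
Set $p=2^{n+2}$.
\begin{Prop}\label{P:key}
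There is a constant $C_0$ with the following property. Let $K$ be a field over $B$, let $q\ge C_0$, and let $\f,\psi\in\CPSH(X_K)$ satisfy
\[
  -q\le\f\le\psi\le q,\qquad E(\psi)-E(\f)\le q^{-p}.
\]
Then $\psi\le\f^r+C_0/q$, where $r=e^{-q}$.
\end{Prop}
\begin{proof}
After extending $K$, we may assume that it is large and prove the inequality at a $K$-point. Take any $L$ from Lemma~\ref{L:proj}. After reordering the $L_i$, represent the point by $x\in\hat X(K)$ such that $y=Lx$ satisfies $y_0=1=\|y\|$. Put $\sigma=e^{-q^3}$. For $h$ in the $n$-dimensional polydisc of radius $\sigma$, write $Z_h=Z(y+(0,h))$. The points of $Z_h$ have norm between $c$ and $C$.

Choose $r_1=cr$ so that $\|x'-x\|\le2r_1$ implies $d(x,x')\le r$. For each $z\in Z_0$ with $\|z-x\|>r_1$, pick an index $i$ with $|z_i-x_i|>r_1$, and let $G(x')$ be the product of the corresponding factors $x'_i-z_i$. Then $|G(x)|\ge r_1^V$ and $|G|\le C$ on $Z_h$. By Lemma~\ref{L:proj}(b), if $q$ is large, every $x'\in Z_h$ satisfies
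\begin{equation}\label{e:dich}
  \|x'-x\|\le2r_1\qquad\text{or}\qquad|G(x')|\le C\sigma^\kappa.
\end{equation}
Fix a rational number $\eta$ with $3\le\kappa q^2\eta\le4$. In either case of~\eqref{e:dich},
\begin{equation}\label{e:phi}
  \hat\f(x')+\eta\log|G(x')|\le\f^r(x)+\log\|x\|+C/q.
\end{equation}
In the first case this follows from the definition of $\f^r$. In the second, the left side is at most $C-2q$, whereas $\f^r\ge-q$.

The function $\Psi(h)=\max_{Z_h}(\hat\psi+\eta\log|G|)$ satisfies $\Psi(0)\le\int\Psi\,d\tau$. For $\psi\in\FS(X_K)$ this follows from~\S\ref{S:proj}, and it passes to uniform limits. Moreover $\Psi(0)\ge\hat\psi(x)-C/q$. With $u=\psi-\f\ge0$, we deduce from~\eqref{e:phi} that
\begin{equation}\label{e:point}
  \psi(x)\le\f^r(x)+C/q+\int\max_{Z_h}u\;d\tau(h).
\end{equation}
Define $\chi\in\FS(X_K)$ by
\[
  \hat\chi=\log\max\{|L_0|,\ \sigma^{-1}|L_1-y_1L_0|,\dots,\sigma^{-1}|L_n-y_nL_0|\}.
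\]
Then $|\chi|\le q^3+C$. The measure $V\MA(\chi)$ is the pull-back under $\pi$, with multiplicities, of the measure $\tau$ centered at $y$. So the integral in~\eqref{e:point} is at most $V\int u\,\MA(\chi)$.

Put $a_j=\int u\,\MA(\chi^{[j]},\f^{[n-j]})$. By~\eqref{e:energy}, $a_0\le(n+1)q^{-p}$. Choose $D=Cq^3$ larger than both $\sup u$ and $2\sup|\chi-\f|$. For $\Theta=(\chi^{[j]},\f^{[n-1-j]})$ we have $\langle u,u\rangle_\Theta\le a_j$ and $\langle\chi-\f,\chi-\f\rangle_\Theta\le D$. By Cauchy--Schwarz,
\[
  a_{j+1}=a_j-\langle u,\chi-\f\rangle_\Theta\le a_j+\sqrt{Da_j}\le2\sqrt{Da_j}.
\]
Hence $a_n\le4D(a_0/4D)^{1/2^n}\le Cq^3q^{-4}$, and the result follows from~\eqref{e:point}.
\end{proof}

We record the domination principle, and the form of the openness theorem of~\cite{Jon16} that we need.
\begin{Cor}\label{C:dom}
\begin{itemize}
\item[(i)] If $\f,\psi\in\CPSH(X_K)$ and $\psi\le\f$ almost everywhere for $\MA(\f)$, then $\psi\le\f$.
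\item[(ii)] Every nonempty open subset of $X_b$ has positive measure for $\MA(\f)$, for some $\f\in\FS(X)$. The map $\lambda$ is open, so $b\mapsto\sup_{X_b}f$ is continuous for every $f\in C^0(X^\an)$.
\end{itemize}
\end{Cor}
\begin{proof}
In~(i), we have $E(\max\{\f,\psi\})=E(\f)$ by~\eqref{e:energy}; let $q\to\infty$ in the proposition. For~(ii), let $U\subset X^\an$ be an open neighborhood of $x\in X_b$. By density there are $\f,\psi\in\FS(X)$ with $\psi(x)>\f(x)$ and $\psi<\f$ outside $U$. By~(i), $\int(\psi-\f)_+\MA(\f)$ is positive on $X_b$. By Proposition~\ref{P:MA} it is positive on nearby fibers, which must therefore meet $U$.
\end{proof}

\subsection{Regularization}
On projective space, psh functions can be regularized using linear maps close to the identity. We transport this classical device to $X$ through a projection, with a Bezoutian as a weight to suppress the unwanted sheets.
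\begin{Lemma}\label{L:reg}
Let $K$ be an infinite non-Archimedean field over $B$. Given $M,\e>0$ and $0<r<1$, there is $\sigma>0$ such that for every $\f\in\FS(X_K)$ with $|\f|\le M$, there exists $\theta\in\FS(X_K)$ with
\[
  \f^\sigma-\e\le\theta\le\f^r+\e.
\]
\end{Lemma}
\begin{proof}
Here the constants may depend on $K$, but not on $\f$. As above, choose finitely many tuples $\mathbf f=(f_1,\dots,f_{N-n},L)$ over $K$, with $L$ finite on $\hat X$, whose Jacobian determinants have no common zero on $X_K$. Write $\mathbf f(x)-\mathbf f(x')=J(x,x')(x-x')$, where $J$ is a square matrix of polynomials with homogeneous rows. Then $\Delta=\det J$ is homogeneous, say of total degree $e$, and $\Delta(x,x)$ is the Jacobian determinant. By Cramer's rule,
\begin{equation}\label{e:bez}
  |\Delta(x,x')|\,\|x-x'\|\le C\|Lx-Lx'\|
\end{equation}
on bounded parts of $\hat X\times\hat X$. For small $\delta>0$ and small rational $\eta>0$, set
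\[
  \hat u(x)=\sup\bigl\{(1-e\eta)\hat\f(x')+\eta\log|\Delta(x,x')|\bigr\}.
\]
The supremum is over all matrices $h$ with $\|h\|\le\delta$ and all $x'\in Z((1+h)Lx)$, defined over extensions of the residue field of $x$.

The expression in braces is a finite maximum of terms $D^{-1}\log|G(x,x')|+\text{const}$, with $G$ homogeneous of total degree $D$. Apply~\eqref{e:roots} to eliminate $x'$, and then take Gauss norms to eliminate $h$. This writes $\hat u$ as a finite maximum of terms $(\deg F)^{-1}\log|F(x)|+\text{const}$, with $F$ a form over $K$. Hence the maximum $\theta$ of $-M$ and of the functions $u$, for all our tuples, lies in $\FS(X_K)$.

Normalize $\|x\|=1$, and fix $\eta$ so that $C(M+1)\eta\le\e$. The points $x'$ with $\|x'-x\|\le r$ contribute at most $\f^r(x)+\e$ to the supremum. By~\eqref{e:bez}, the others contribute at most $M+C+\eta\log(C\delta/r)$, which is less than $-M$ if $\delta$ is small. This gives the upper bound.

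Now let $d(x,x')\le\sigma$, and scale $x'$ so that $\|x'-x\|\le\sigma$. If $\sigma$ is small, then $x'$ is admissible for every tuple, and $|\Delta(x,x')|\ge c$ for one of them. Thus $\theta(x)\ge\f(x')-\e$.
\end{proof}

\subsection{Proof of Theorem C}
We first show that $P(f)$ is continuous on a single fiber, say over $K$. We may assume that $K$ is non-Archimedean. If $K$ is finite, we can pass to its algebraic closure. This does not change the envelope, since the maximum of the Galois conjugates of a Fubini--Study function is Fubini--Study over $K$, by the formula for the largest root used in~\eqref{e:roots}. So let $K$ be infinite.

Put $M=\sup|f|$, fix $\e>0$, and choose $r$ with $f^r\le f+\e$. Take $\sigma$ from Lemma~\ref{L:reg}, and then $q\ge\max\{C_0,M\}$ with $e^{-q}\le\sigma$ and $C_0/q\le\e$. Among the functions in $\FS(X_K)$ lying between $-M$ and $f$, pick $\f$ whose energy is within $q^{-p}$ of the supremum, and let $\theta$ be its regularization. For any $\psi\le f$ in $\FS(X_K)$, Proposition~\ref{P:key} applied to $\max\{\f,\psi\}$ gives $\psi\le\f^\sigma+\e\le\theta+2\e$. Also $\theta\le f+2\e$. By Dini's lemma, $P(f)$ is the supremum of these $\psi$. Hence $|P(f)-\theta|\le2\e$, and $P(f)\in\CPSH(X_K)$.

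We now let the fiber vary. Fix $b\in B$ and $\e>0$, and choose $\theta\in\FS(X)$ with $|P(f)-\theta|<\e$ on $X_b$. Take $q\ge C_0$ so large that
\[
  q>\sup|f|,\qquad C_0/q\le\e,\qquad\theta^r\le\theta+\e\quad\text{for $r=e^{-q}$}.
\]
By the first step,~\eqref{e:orth} holds on $X_b$. Approximating $P(f)$ there from below, we find $\f\in\FS(X)$ such that
\[
  -q<\f<\min\{f,\theta+\e\},\qquad\int(f-\f)\MA(\f)<q^{-p}
\]
on $X_b$. By Proposition~\ref{P:MA}, these inequalities persist on all fibers $X_{b'}$ near $X_b$, as does $\theta-\e<f$. If $\psi\in\FS(X_{b'})$ and $\f\le\psi\le f$, then $E(\psi)-E(\f)<q^{-p}$ by~\eqref{e:energy}. Proposition~\ref{P:key} gives $\psi\le\f^r+\e\le\theta+3\e$. Therefore
\[
  \theta-\e\le P(f)\le\theta+3\e
\]
over a neighborhood of $b$. This proves that $P(f)$ is continuous. The statement about equilibrium measures follows from Proposition~\ref{P:MA}.\qed

\section{Compactness}\label{S4}
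\subsection{Proof of Theorems A and A$'$}
Extend each $\psi\in\cP$ by $-\infty$ outside its fiber, and put $s_f(\psi)=\sup(\psi-f)$ for $f\in C^0(X^\an)$. Then $|s_f(\psi)|\le\sup|f|$ and $\psi=\inf_f(f+s_f(\psi))$. So $\cP$ embeds in a product of compact intervals. Taking $f$ pulled back from $B$ shows that $\cP\to B$ is continuous.

To see that the image is closed, let $(\psi_j)$ be a net such that $s_f(\psi_j)$ converges to a number $s(f)$ for every $f$. The base points converge to some $b$. The function $\psi=\inf_f(f+s(f))$ is upper semicontinuous, equals $-\infty$ outside $X_b$, and satisfies $\sup(\psi-f)\le s(f)$.

Conversely, suppose that $\psi<f+c$ for a real number $c$. By compactness, $\min_i(f_i+s(f_i))<f+c$ for finitely many $f_i$. Then $\psi_j<f+c$ for large $j$, so $s(f)\le c$. Thus $s(f)=\sup(\psi-f)$, and in particular $\sup\psi=0$.

It remains to show that $\psi$ is psh. We have $s_f(\psi_j)=\sup(\psi_j-P(f))$ for all $j$. Since $P(f)$ is continuous by Theorem~C, we can pass to the limit and get $s(f)=s(P(f))$. Hence $\psi<f$ implies $\psi\le P(f)\le f$. On $X_b$, the function $\psi$ is therefore the limit of the decreasing net $(P(f))_{f>\psi}$. So $\psi\in\cP$, and $\cP$ is compact.

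By Corollary~\ref{C:dom}(ii), each $\f\in\FS(X)$ defines a continuous section $b\mapsto\f|_{X_b}-\sup_{X_b}\f$ of $\cP\to B$. By Dini's lemma, the values of these sections are dense in each fiber. So the map is open, which proves Theorem~A$'$.

For Theorem~A, let $R$ be a localization of $\C[t^{\pm1}]$ over which the family is smooth. Let $B$ consist of the $t$-adic norm with $|t|=e^{-1}$ and of the seminorms $f\mapsto|f(a)|^{\rho(a)}$, for $a$ in a small punctured closed disc. Then $B$ is a closed disc and $X^\an=\cX^\sharp$, see~\cite[\S4]{Jon16}. The fiber of $\cP$ over $a\ne0$ differs from $\rho(a)\cP_a$ only by the change from the Euclidean norm to the maximum norm. This alters the functions by $O(\rho(a))$, uniformly, so the result follows.\qed

\smallskip
We note for later use that if $\psi_j\to\psi$ in $\cP$ and $U\subset X^\an$ is open, then
\begin{equation}\label{e:open}
  \sup_U\psi\le\liminf_j\sup_U\psi_j.
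\end{equation}
To see this, test against functions $f\ge0$ that vanish at a given point of $U$ and are large outside $U$.

\subsection{Uniform approximation}
\begin{ThmD}
Let $(K_i)_{i\in I}$ be large fields over $B$, and let $\psi_i\in\PSH(X_{K_i})$ have supremum zero. For all $r,\e>0$ there exists $\theta\in\FS(X_I)$ such that
\[
  \psi_i\le\theta\le\psi_i^r+\e\quad\text{on $X_{K_i}^\an$ for every $i\in I$.}
\]
\end{ThmD}
Since the family is arbitrary, the degree needed to approximate a psh function in this sense depends on neither the function nor the field.
\begin{proof}
As $\psi_i^r$ is upper semicontinuous, a lower bound on it by a continuous function need only be checked at $K_i$-points. A family of points $a_i\in X(K_i)$, normalized by $\|a_i\|=1$, defines a section $a$ of $X_I$, and $d(a,\cdot)$ is continuous on $X_I^\an$.

We first claim that there is a constant $M$, depending on $r$, with $\psi^r\ge-M$ for all normalized psh functions $\psi$ over all large fields. Otherwise there is a sequence with $\psi_j^r(a_j)\to-\infty$. By Theorem~A$'$ over $\beta\N$, it converges along a free ultrafilter to a psh function $\psi$ with supremum zero. By~\eqref{e:open}, $\psi=-\infty$ on the nonempty open set $\{d(a,\cdot)<r\}$ of the limit fiber. This set has positive measure for some $\MA(\chi)$, by Corollary~\ref{C:dom}(ii). So $\int\f\,\MA(\chi)\to-\infty$ when $\f$ decreases to $\psi$, by Dini's lemma. This contradicts~\eqref{e:supmean} and~\eqref{e:CLN}.

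We may now replace $\psi_i$ by $\max\{\psi_i,-M\}$, which does not change $\psi_i^r$. Fix $\fu\in\beta I$, and let $\psi\ge-M$ be the limit of the $\psi_i$ along $\fu$. Write $\psi$ as the limit of a decreasing net $(\f_k)$ in $\CPSH(X_\fu)$. The energies $E(\f_k)$ converge. By Proposition~\ref{P:key}, there is an index $k$ with $\f_k\le\f_l^{r/2}+\e$ for all $l\ge k$. Closed balls are compact, so letting $l$ increase gives $\f_k\le\psi^{r/2}+\e$ at all rational points.

Choose $\theta_\fu\in\FS(X_I)$ with $\f_k<\theta_\fu<\f_k+\e$ on $X_\fu$. Then $\psi_i<\theta_\fu$ for $\fu$-almost all $i$. We also have $\theta_\fu\le\psi_i^r+3\e$ for $\fu$-almost all $i$. Indeed, points $a_i$ where this fails would give, by~\eqref{e:open},
\[
  \theta_\fu(a)\ge\lim_\fu\psi_i^r(a_i)+3\e\ge\psi^{r/2}(a)+3\e
\]
on $X_\fu$, a contradiction.

By compactness of $\beta I$, the set $I$ has a finite partition such that one function $\theta_\fu$ works on each part. Multiply its forms by the idempotent of that part, and take the maximum over the parts. This gives $\theta$, with $3\e$ in place of $\e$.
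\end{proof}

\begin{Cor}\label{C:izumi}
There is a constant $M_0\ge1$ such that $\psi^{e^{-q}}\ge-M_0q$ for all $q\ge1$, all large fields $K$ over $B$, and all $\psi\in\PSH(X_K)$ with supremum zero.
\end{Cor}
\begin{proof}
The seminorms $|\cdot|_b^{1/q}$, for $b\in B$ and $q\ge1$, have compact closure. Over this new base, apply the claim in the preceding proof with $r=e^{-1}$ to the function $\psi/q$ and the field $(K,|\cdot|^{1/q})$.
\end{proof}

\section{The Monge--Amp\`ere equation}\label{S5}
Let $K$ be a large field over $B$. A Radon probability measure $\mu$ on $X_K^\an$ is \emph{regular}, with constants $C_1,\alpha>0$, if
\begin{equation}\label{e:regular}
  \int(\psi^r-\psi)\,d\mu\le C_1r^\alpha(1+\sup|\psi|)
\end{equation}
for all $\psi\in\CPSH(X_K)$ and $0<r\le1$. It is enough to check this for small $r$.

A \emph{family of measures} on $X$ assigns a Radon probability measure $\mu_K$ on $X_K^\an$ to every field $K$ over $B$, compatibly with push-forward under field extensions. The family is \emph{continuous} if $b'\mapsto\mu_{\cH(b')}$ is weakly continuous over every base $(R',B')$ mapping to $(R,B)$. It is \emph{regular} if~\eqref{e:regular} holds for all large $K$ with the same constants.
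\begin{ThmBp}
Let $\mu$ be a regular family of measures. Then $\mu$ is continuous if and only if there is a continuous function $\f$ on $X^\an$, psh with supremum zero on each fiber, such that $\MA(\f)=\mu_K$ on $X_K^\an$ for every $K$.
\end{ThmBp}
\begin{Rmk}\label{R:weak}
It is necessary to allow base changes in the definition of continuity. For the constant family $\P^1$ over the hybrid disc, let $\mu_a$ be the Haar measure on the circle $|z-\rho(a)|=|a|$. These measures are uniformly regular, and they converge weakly to the Dirac mass at the Gauss point, whose potential is zero. But the rescaled potential of $\mu_a$ tends to $-1$ on the circle.
\end{Rmk}

\subsection{Stability}
Let $\mu$ be a regular measure over a large field $K$. The constants may now also depend on $C_1$ and $\alpha$, but not otherwise on $K$ or $\mu$.

Let $\psi\in\CPSH(X_K)$ have supremum zero. Apply~\eqref{e:regular} to $\max\{\psi,-2M_0q\}$ with $r=e^{-q}$. By Corollary~\ref{C:izumi}, we get
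\begin{equation}\label{e:tail}
  \mu\{\psi\le-2M_0q\}\le Ce^{-\alpha q}\quad\text{for $q\ge1$}.
\end{equation}
In particular the functional $F(\psi)=E(\psi)-\int\psi\,d\mu$, which is concave and invariant under adding constants, is bounded above. A \emph{maximizing sequence} is a sequence $\f_j\in\CPSH(X_K)$ with $\sup\f_j=0$ and $F(\f_j)\to\sup F$. Given such a sequence and $\theta\in\CPSH(X_K)$, set
\[
  \f_{j,s}=\max\{\f_j,\theta-s\},\qquad a(s)=\limsup_j\int(\theta-s-\f_j)_+\,d\mu.
\]
Since $F(\f_{j,s})\le\sup F$, we have
\begin{equation}\label{e:gap}
  \limsup_j\bigl(E(\f_{j,s})-E(\f_j)\bigr)\le a(s).
\end{equation}
\begin{Lemma}\label{L:stab}
There is a constant $q_0\ge4C_0$ such that if $q\ge q_0$, $|\theta|\le q-1$ and $a(0)<q^{-p}$, then $a(4C_0/q)=0$.
\end{Lemma}
\begin{proof}
Put $r=e^{-q}$ and $t=2C_0/q$. Suppose that $0\le s\le1-t$ and $a(s)<q^{-p}$. By~\eqref{e:gap}, Proposition~\ref{P:key} applies to $\f_{j,1}\le\f_{j,s}$ for large $j$, and gives $\f_{j,s}\le\f_{j,1}^r+t/2$. On the set $W_j=\{\f_j<\theta-s-t\}$ we have $\f_{j,1}\le\f_{j,s}-t$, and hence $\f_{j,1}^r-\f_{j,1}\ge t/2$. So $\mu(W_j)\le Cq^2e^{-\alpha q}$ by~\eqref{e:regular}.

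By~\eqref{e:tail}, the norm of $\theta-\f_j$ in $L^2(\mu)$ is at most $Cq$. The Cauchy--Schwarz inequality now gives
\[
  a(s+t)\le Cq^2e^{-\alpha q/2}<(2q)^{-p},
\]
provided that $q_0$ is large. Starting from $s=0$, repeat this with $q,2q,4q,\dots$. The increments $t$ add up to $4C_0/q\le1$, and $a$ is nonincreasing.
\end{proof}

\begin{Prop}\label{P:solve}
For every regular measure $\mu$ over a large field $K$, there is a unique $\f\in\CPSH(X_K)$ with $\sup\f=0$ and $\MA(\f)=\mu$.

If the measures $\mu_i$ over large fields $K_i$, $i\in I$, are regular with the same constants, then their solutions are the restrictions of a single function on $X_I^\an$, which is a uniform limit of elements of $\FS(X_I)$.
\end{Prop}
\begin{proof}
Uniqueness was recalled in~\S\ref{S1}. By~\eqref{e:tail}, Lemma~\ref{L:stab} applies to the constant $\theta=1-M$, with $q=M$, for a large uniform constant $M$. Thus $a(1)=0$, and replacing $\f_j$ by $\max\{\f_j,-M\}$ gives a maximizing sequence with values in $[-M,0]$. By Mazur's lemma and the concavity of $F$, we may assume that it is Cauchy in $L^2(\mu)$: take convex combinations, pass to a subsequence along which the suprema converge, and normalize again.

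It follows that $E(\max\{\f_i,\f_j\})-E(\f_i)\to0$ as $i,j\to\infty$. By Proposition~\ref{P:key}, for all $\sigma,\e>0$ we have
\begin{equation}\label{e:cauchy}
  \f_j\le\f_i^\sigma+\e\quad\text{for all large $i$ and $j$}.
\end{equation}
Theorem~D gives functions $\psi_i\in\FS(X_K)$ with $\f_i\le\psi_i\le\f_i^r+\e$. They are restrictions of one continuous function on $X_\N^\an$, so there is $\sigma>0$ with $\psi_i^\sigma\le\psi_i+\e$ for all $i$. Fix a large $i$. By~\eqref{e:cauchy} and~\eqref{e:regular}, the function $\psi_i+2\e$ dominates $\f_j$ for all large $j$, and is within $4\e+Cr^\alpha$ of it in $L^1(\mu)$.

Letting $\e$ and $r$ tend to zero, we obtain functions $\theta_k\in\FS(X_K)$ with
\[
  \f_j\le\theta_k\le1/k,\qquad\int(\theta_k-\f_j)\,d\mu\le1/k\qquad\text{for $j\ge j(k)$}.
\]
In particular $F(\theta_k)\to\sup F$. By Lemma~\ref{L:stab} and~\eqref{e:gap}, there are numbers $s_k\to0$ such that $E(\max\{\f_j,\theta_k-s_k\})-E(\f_j)\to0$ as $j\to\infty$, for each large $k$. Given $l$ and $\sigma,\e>0$, Proposition~\ref{P:key} then shows that for large $j$,
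\[
  \theta_k-s_k\le\f_j^\sigma+\e\le\theta_l^\sigma+\e.
\]
Hence $\theta_k-s_k\le\theta_l$ for all large $k$ and $l$. So $\theta_k$ converges uniformly to a maximizer $\f$ of $F$, with $\f\ge-M$ and $\sup\f=0$.

For a continuous function $f$, we have
\[
  E(P(\f+tf))-\int(\f+tf)\,d\mu\le F(P(\f+tf))\le F(\f),
\]
with equality at $t=0$. Differentiating by means of~\eqref{e:orth} gives $\MA(\f)=\mu$.

Finally, let $\f_i$ be the solutions for the measures $\mu_i$. By Theorem~D and~\eqref{e:regular}, there is $\theta\in\FS(X_I)$ with $\f_i\le\theta\le\e$ on $X_{K_i}^\an$ and $\int(\theta-\f_i)\,d\mu_i\le\e+Cr^\alpha$. Apply Lemma~\ref{L:stab} to the constant maximizing sequence $\f_i$, and then Corollary~\ref{C:dom}(i). This shows that $\sup(\theta-\f_i)\to0$ uniformly in $i$, as $\e$ and $r$ tend to zero. The fibers over $I$ are dense in $X_I^\an$ by Corollary~\ref{C:dom}(ii), so these functions $\theta$ converge uniformly on all of $X_I^\an$.
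\end{proof}

\subsection{Proof of Theorem B$'$}
If $\f$ exists, then $\mu$ is continuous by Proposition~\ref{P:MA}, applied over each base. Conversely, assume that $\mu$ is continuous. For each large $K$, let $\f_K$ be the solution given by Proposition~\ref{P:solve}.

Given large fields $(K_i)_{i\in I}$, let $\Phi$ be the continuous extension of the $\f_{K_i}$ to $X_I^\an$. The measures $\MA(\Phi)$ and $\mu$, and the fiberwise supremum of $\Phi$, all vary continuously over $\beta I$, in which $I$ is dense. By uniqueness,
\begin{equation}\label{e:ultra}
  \Phi|_{X_\fu}=\f_{\cH(\fu)}\quad\text{for all $\fu\in\beta I$}.
\end{equation}

We claim that if $K\subset K'$ are large, then $\f_{K'}$ is the pull-back of $\f_K$. Let $I$ be the directed set of pairs $(S,\delta)$, with $S\subset K'$ finite and $0<\delta\le1$. The $K$-points are dense in the analytification of $\operatorname{Spec}K[S]$, so there is a homomorphism of $K$-algebras $K[S]\to K$ that changes the absolute values of the elements of $S$ by at most $\delta$. Take $K_i=K$ for all $i$, and let $\fu$ be an ultrafilter containing all tails of $I$. These homomorphisms define an isometric embedding $K'\to\cH(\fu)$ over $K$.

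For this constant family, $\Phi$ is the pull-back of $\f_K$. By~\eqref{e:ultra}, the pull-back of $\f_K$ to $X_\fu$ has Monge--Amp\`ere measure $\mu_{\cH(\fu)}$. Pushing forward to $X_{K'}^\an$ and using uniqueness proves the claim.

Any two points over the same $x\in X^\an$ are images of a single point over a common large field. By the claim, the $\f_K$ therefore descend to a function $\f$ on $X^\an$. Now take $I=B$, with $K_b$ a large extension of $\cH(b)$. By~\eqref{e:ultra}, the pull-back of $\f$ to $X_I^\an$ is the continuous function $\Phi$. Since $X_I^\an\to X^\an$ is a continuous surjection of compact spaces, $\f$ is continuous. It is psh on each fiber, because a continuous function that becomes psh after a field extension is psh; see~\cite[\S7]{BE21} or the introduction of~\cite{BGM22}.\qed

\subsection{Proof of Theorem B}
The measures $g\,\MA(\chi)$ form a continuous family, by Proposition~\ref{P:MA} over each base. As $g$ is bounded, Theorem~B follows from Theorem~B$'$ and the next lemma.
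\begin{Lemma}
If $\chi$ is continuous, H\"older and psh on each fiber, then the family $\MA(\chi)$ is regular.
\end{Lemma}
\begin{proof}
The constants may now depend on $\chi$. Fix a large field $K$ and one of the maps $L$ of Lemma~\ref{L:proj}. For $\psi\in\CPSH(X_K)$, define
\[
  \hat\psi_L(y)=\frac1V\sum_{z\in Z(y)}\hat\psi(z).
\]
Then $\psi_L\in\CPSH(\P^n_K)$, and
\begin{equation}\label{e:trace}
  V\hat\psi_L\circ L=\hat\psi+(V-1)\hat\psi'\quad\text{for some $\psi'\in\CPSH(X_K)$}.
\end{equation}
This is classical in the Archimedean case. Otherwise we may assume that $\psi$ is Fubini--Study, so that $m\hat\psi$ is the logarithm of the Gauss norm of $F_a=\sum_ja_jF_j$ as a polynomial in $a$. The two functions are then given by the Gauss norms of $\operatorname{Nm}(F_a)$ and $\operatorname{Nm}(F_a)/F_a$, where $\operatorname{Nm}$ is the norm under $\pi$. The quotient is a polynomial by the Cayley--Hamilton theorem.

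Applying~\eqref{e:trace} to $\chi$ shows that $\pi_*\MA(\chi)\le V^n\MA(\chi_L)$. By Lemma~\ref{L:proj}(b), the function $\chi_L$ is H\"older, with uniform constants.

It suffices to check~\eqref{e:regular} for $\psi\in\FS(X_K)$ and small $r$. Put $\sigma=\sqrt r$, let $h$ range over the polydisc of $(n+1)\times(n+1)$ matrices with $\|h\|\le\sigma$, and set
\[
  D_L(y)=\int\hat\psi_L((1+h)y)\,d\tau(h)-\hat\psi_L(y).
\]
This is a continuous function on $\P_K^{n,\an}$, and it is nonnegative by~\eqref{e:submean}. We claim that
\begin{equation}\label{e:DL}
  \psi^r-\psi\le V\sum_LD_L\circ L+C\sigma(1+\sup|\psi|).
\end{equation}
To prove this at a point $x$ with $\|x\|=1$, take $L$ as in Lemma~\ref{L:proj}(c). Let $x_h$ be the point near $x$ with $Lx_h=(1+h)Lx$. By~\eqref{e:trace} and the submean inequality for $\hat\psi'(x_h)$,
\[
  \int\hat\psi(x_h)\,d\tau(h)-\hat\psi(x)\le VD_L(Lx).
\]
A point at chordal distance at most $r$ from $x$ is represented by some $x_{h_0}$ with $\|h_0\|\le Cr$. In the non-Archimedean case, $\hat\psi(x_{h_0})\le\int\hat\psi(x_h)\,d\tau$. In the Archimedean case, the Poisson formula gives the same inequality up to $C(r/\sigma)(1+\sup|\psi|)$. The constant is uniform, since the ratio of the Euclidean radii is $(Cr/\sigma)^{1/\rho}\le Cr/\sigma$. This proves~\eqref{e:DL}.

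It remains to show that $\int D_L\,\MA(\chi_L)\le C\sigma^\beta$ for some uniform $\beta>0$. Let $\xi\in\CPSH(\P^n_K)$ be within $\sigma$ of $\chi_L$, and let $\gamma=1+h$ be defined over $K$, with $\|h\|\le\sigma$. Then $|\hat\xi\circ\gamma^{\pm1}-\hat\xi|\le C\sigma^\beta$, as $\chi_L$ is H\"older. Write $\hat\psi_L=\hat\xi+(\psi_L-\xi)$, and note that $\gamma_*\MA(\xi)$ is the Monge--Amp\`ere measure attached to $\hat\xi\circ\gamma^{-1}$. From~\eqref{e:CLN} we get
\[
  \int(\hat\psi_L\circ\gamma-\hat\psi_L)\,\MA(\xi)\le C\sigma^\beta.
\]
In the Archimedean case, take $\xi=\chi_L$ and average over $h$.

In the non-Archimedean case, take $\xi$ Fubini--Study, so that $\MA(\xi)$ has finite support. Since the residue field of $K$ is infinite, some $h$ defined over $K$ realizes the Gauss norms that define $D_L$ at all points of this support. Thus $\int D_L\,\MA(\xi)\le C\sigma^\beta$, and we let $\xi$ tend to $\chi_L$.
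\end{proof}

\subsection{Arbitrary degenerations}
Let $S\subset\C^l$ be a closed algebraic subvariety, and let $X\subset\P^N\times S$ be smooth and projective over $S$, with connected fibers. Put $H(s)=e+\|s\|$ and $\rho(s)=1/\log H(s)$. Let $B$ be the closure of the set of seminorms $f\mapsto|f(s)|^{\rho(s)}$ on the coordinate ring of $S$; it is compact. A sequence $s_j\to\infty$ gives large fields $(\C,|\cdot|^{\rho(s_j)})$ over $B$, and hence a space $X_\N^\an$. Its fibers over free ultrafilters are non-Archimedean.
\begin{Cor}\label{C:seq}
Fix $A>0$. For $s\in S$ and a probability measure $\mu\le H(s)^A\omega^n$ on $X_s$, let $\f$ be the continuous $\omega$-psh solution of
\[
  V^{-1}(\omega+dd^c\f)^n=\mu,\qquad\sup\f=0.
\]
\begin{itemize}
\item[(i)] For every $\e>0$ there is an integer $m$, independent of $s$ and $\mu$, such that $\f$ is within $\e\log H(s)$ of $m^{-1}\log\max_j|F_j|$ for suitable forms $F_j$ of degree $m$, measured in the Fubini--Study metric.
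\item[(ii)] For any sequence $(s_j,\mu_j)$ with $s_j\to\infty$, the functions $\rho(s_j)\f_j$ extend continuously to $X_\N^\an$. On the fiber over a free ultrafilter $\fu$, the extension is psh, and its Monge--Amp\`ere measure is $\lim_\fu\mu_j$.
\end{itemize}
\end{Cor}
\begin{proof}
By Propositions~\ref{P:solve} and~\ref{P:MA}, it suffices to show that these measures are regular with uniform constants. Write $H=H(s)$. By Lemma~\ref{L:proj}(c), the manifold $X_s$ has an atlas of at most $H^C$ charts modeled on the unit ball, with bi-Lipschitz constants at most $H^C$, such that the half balls still cover. In a chart, $\hat\psi$ is a psh function $u$ bounded by $M=C(1+\sup|\psi|)$. Distance $r$ for $|\cdot|^{\rho(s)}$ corresponds to Euclidean distance at most $\delta=H^{C+\log r}$.

By the submean inequality, the supremum of $u$ on the ball of radius $\delta$ around $z$ exceeds its mean on the ball of radius $\sqrt\delta$ around $z$ by at most $CM\sqrt\delta$. By Fubini's theorem, the integrals of this mean and of $u$ over the half ball differ by at most $CM\sqrt\delta$. Summing over the charts, we obtain
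\[
  \int(\psi^r-\psi)\,d\mu\le MH^{C+A+\frac12\log r}.
\]
As $H\ge e$, this is at most $Mr^{1/4}$ when $\log r\le-4(C+A)$.
\end{proof}
The corollary applies to the Ricci-flat metrics of any such family of Calabi--Yau manifolds. Indeed, the ratio between the maximum and the minimum on $X_s$ of the density of the Calabi--Yau measure with respect to $\omega^n$ is a continuous semialgebraic function on $S$. It is therefore bounded by a power of $H$.

\end{document}
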